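\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Peak}{\mathsf{Peak}}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\Twin}{\mathsf{Twin}}
\newcommand{\Tie}{\mathsf{Tie}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
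\newtheorem{lemma}[theorem]{Lemma}

\title{The essential singularity in the slow bond problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the maximal current of the totally asymmetric simple
exclusion process with one bond of rate $r<1$ satisfies
$\frac14-J(r)=\exp\{-(\mathsf a+o(1))/(1-r)\}$ as $r\uparrow1$, and we
identify the constant $\mathsf a$. It is expressed through the Airy$_2$
process and as a Painlev\'e~II integral, with numerical value about
$2.04$. This confirms, on the exponential scale, a prediction of Costin,
Lebowitz, Speer and Troiani. In last passage percolation, a reinforced
line has a sharp critical strength $3\mathsf a/(2\log n)$ at length $n$.
The proof defines an effective strength of the line at each scale and
computes its increment from one scale to the next to second order.
\end{abstract}
\maketitle
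\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In last passage percolation (LPP), the vertices of the planar lattice
carry independent weights, and a geodesic is a directed path of largest
weight between its endpoints. For exponential weights, a geodesic of
length $n$ has weight fluctuations of order $n^{1/3}$ and wanders a
distance of order $n^{2/3}$. The rescaled passage times converge to the
directed landscape \cite{DOV22,DV21}.

How much must the environment change before this geometry responds?
For noise applied everywhere in Brownian LPP, Ganguly and Hammond
\cite{GH24} located the threshold at $n^{-1/3+o(1)}$, and Bhatia
\cite{Bha26} removed the correction on the stable side. We answer the
question, including the leading constant, for a perturbation supported on
one line. This is the slow bond problem of Janowsky and Lebowitz
\cite{JL92}.

Two natural questions are left open.
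\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item What is the prefactor of the essential singularity? Our error term
in the exponent is not quantitative.
\item Does the model converge, at the length where the line first
matters, to a directed landscape with a pinning line?
\end{enumerate}

\subsection{Slow bonds and perturbations of LPP}
Consider the totally asymmetric simple exclusion process on $\ZZ$ in which
one bond has rate $r\le1$ and all others have rate one. Let $J(r)$ be its
maximal current, so that $J(1)=1/4$. Basu, Sidoravicius and Sly
\cite{BSS14} proved that $J(r)<1/4$ for every $r<1$. From sixteen terms of
a formal series, Costin, Lebowitz, Speer and Troiani \cite{CLST12} had
predicted
\[
 \tfrac14-J(r)\simeq\gamma e^{-a/(1-r)},\qquad a\approx2.
\]
Sarkar, Sly and Zhang \cite{SSZ21} proved that the left side is smaller
than every power of $1-r$. They noted that the method of \cite{BSS14}
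gives at best a lower bound $e^{-C/(1-r)^2}$, and left the prediction
open.

Our starting point is the scale-by-scale comparison of \cite{Bha26}. We
keep three ideas from it and from \cite{GH24}. One compares optimised
values, and never estimates the old weight of the new geodesic. A change
of route is charged to twin peaks of a static profile. Paths that shadow a
geodesic without touching it are excluded by the FKG inequality, as also
in \cite{BSS19,GH23}. In \cite{Bha26} the perturbation becomes
geometrically weaker at finer scales, so the errors can be summed. A line
defect is marginal: all scales contribute comparably, and each amplifies
those below it. The contributions must therefore be computed exactly.

We also use Pimentel's duality \cite{Pim16}, the Brownian--Bessel picture
of a geodesic from \cite{DSV22}, and averaging over translates of the
defect as in \cite{BSS14}. The measure in Section~\ref{sec:measure} is a
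version of the environment seen from a geodesic \cite{MSZ21}.
Section~\ref{sec:lln} is related to the convergence of geodesic local time
proved in \cite{GZ22}.

\subsection{The model}
We work on $\mathbb V=\{(x,t)\in\ZZ^2:x+t\text{ even}\}$ and call $x$ the
column and $t$ the row. Paths step from $(x,t)$ to $(x\pm1,t+1)$. Under
$\PP$, the weights $\omega_v$ are independent exponentials of mean one.
The weight $w(\pi)$ of a path is the sum over its vertices except the
last, and $T(p,q)$ is the largest weight of a path from $p$ to $q$.

Define $T^\e$ by multiplying the weights in column $0$ by $1+\e$. By
superadditivity, the limit
\[
 \Delta(\e)=\lim_{N\to\infty}N^{-1}\EE T^\e((0,0),(0,2N))-4
\]
exists and is a supremum. The usual correspondence with the exclusion
process \cite{Sep01} gives $J(r)=1/(4+\Delta(\e))$ for $r=1/(1+\e)$.

\subsection{The essential singularity}
Let $\mathfrak A$ be the Airy$_2$ process, $\cB$ a standard two-sided
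Brownian motion, and $\cR$ a two-sided three-dimensional Bessel process
started from zero, all independent. Set
\begin{equation}\label{eq:M}
 M(x)=\EE\max_{y\in\RR}
 \bigl\{\cB(y)+\cR(y)+\mathfrak A(y-x)-(y-x)^2\bigr\}.
\end{equation}

\begin{theorem}[Essential singularity]\label{thm:main}
The function $M$ is smooth, $M''(0)>0$, and
\[
 \lim_{r\uparrow1}\,(1-r)\log\bigl(\tfrac14-J(r)\bigr)=-\mathsf a,
 \qquad \mathsf a=\frac{8}{3M''(0)}.
\]
\end{theorem}

Let $q$ be the Hastings--McLeod solution of $q''=sq+2q^3$, with
$q\sim\mathrm{Ai}$ at $+\infty$. Let $F_2$ be the GUE Tracy--Widom
distribution function, and put
\[
 E=e^{-\int_s^\infty q},\quad \mathsf p=q^2+\tfrac s2-q',\quad
 \mathsf z=\mathsf p(\mathsf p+2q')-q,\quad
 \mathsf y=q\mathsf p-\mathsf p\mathsf z-\tfrac12.
\]

\begin{theorem}[The constant]\label{thm:painleve}
With $s_+=\max(s,0)$,
\[
 M''(0)=-5+\int_\RR\Bigl[3s_+^2+F_2E^4\bigl(24\mathsf p^3\mathsf z
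 +16\mathsf p^2\mathsf y+8\mathsf{zy}-16q\mathsf{pzy}
 -\tfrac{32}3q\mathsf y^2\bigr)\Bigr]ds.
\]
\end{theorem}

A coarse quadrature gives $M''(0)\approx1.31$ and $\mathsf a\approx2.04$.
These digits are not certified, and no proof uses them.

\subsection{The critical strength of a line}

\begin{theorem}[Sharp threshold]\label{thm:threshold}
Let $n\to\infty$ through even integers, with
$\e\log n\to\theta\in[0,\infty)$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\theta<3\mathsf a/2$, then
$\EE\sup_{p,q}(T^\e-T)(p,q)\le C_\theta\e n^{1/3}$, where $p,q$ range over
all pairs in rows $[0,n]$ joined by a path. In particular, $T^\e$ still
converges to the directed landscape.
\item If $\theta>3\mathsf a/2$, then
$\EE T^\e((0,0),(0,n))\ge2n+n^{1/3+c_\theta}$ for large $n$, with
$c_\theta>0$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof}
We spread a stationary bi-infinite geodesic over space with unit density.
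Let $\alpha_n$ be the gain per row when the defect is switched on for $n$
rows. At bounded scales $\alpha_n\sim2\e$. The heart of the paper is the
recursion
\begin{equation}\label{eq:flow}
 \alpha_{2n}=\alpha_n+(\beta\log2+o(1))\alpha_n^2,
 \qquad \beta=M''(0)/8.
\end{equation}
It gives $1/\alpha_n\approx1/(2\e)-\beta\log n$. The defect thus becomes
strong when $\log n\approx1/(2\beta\e)$, and $\Delta$ is about $n^{-2/3}$
at that length. The proof of \eqref{eq:flow} has four steps.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \emph{Bound the interaction of two adjacent blocks.} Their gains add
unless two routes nearly tie. Ties have probability linear in the
tolerance, even jointly with an unlikely event in one block, because the
other block supplies the randomness.
\item \emph{Pass from the stationary geodesic to all geodesics.} This
bounds the largest gain, which is the tolerance in the first step, by a
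multiple of $\alpha_nn^{1/3}$.
\item \emph{Replace the defect by a smooth potential of mass $\alpha_n$.}
The error is $o(\alpha_n)$ and matters only on a tie, which has
probability $O(\alpha_n)$.
\item \emph{Compute the interaction for the smooth potential.} Integration
by parts and duality turn it into the curvature of $M$.
\end{enumerate}

\subsection{Scales and inputs}
Throughout, $n$ is even and $\ell=n^{2/3}$. Rounding to even integers is
omitted. The constants $c,C$ may change from line to line. We use the
following known results.
\begin{enumerate}[label=(I\arabic*),leftmargin=*]
\item\label{I1} \cite{LR10} For $|x|\le3t/4$, the probability that
$T((0,0),(x,t))$ differs from $t+\sqrt{t^2-x^2}$ by more than
$\lambda t^{1/3}$ is at most $Ce^{-c\lambda}$.
\item\label{I2} \cite[Section 3]{Sep18} There is a translation-covariant
Busemann function $B$, defined up to a constant, with
$B(x,t)=\omega(x,t)+\max_\pm B(x\pm1,t+1)$. Define the \emph{dual weights}
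by
\[
 -B(x,t)=\omega^*(x,t)+\max_\pm\bigl(-B(x\pm1,t-1)\bigr).
\]
The increments of $B$ along row $t$ have the Laplace density
$\frac14e^{-|y|/2}$, and the dual weights above row $t$ are exponentials
of mean one. All these variables are independent, and are functions of the
weights in rows $\ge t$. Reversing time gives a function $F$ with
$F(x,t)=\omega(x,t)+\max_\pm F(x\pm1,t-1)$ and its own dual weights.
\item\label{I3} \cite[Theorem 2]{BSS19} The \emph{forward geodesic} from a
vertex always steps to the neighbour with larger $B$. Those from adjacent
vertices of a row stay disjoint for $u$ rows with probability at most
$Cu^{-2/3}$.
\item\label{I4} \cite{DV21} The field
$[T((2\ell x,ns),(2\ell y,nt))-2n(t-s)]/(2n^{1/3})$ converges in law,
locally uniformly on $\{s<t\}$, to the directed landscape $\cL$. Poissonian
LPP has the same limit.
\item\label{I5} \cite[Theorem 1]{Bha23},
\cite[proof of Corollary 3.5]{DSV22} Almost surely, every compact interior
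segment of every geodesic of $\cL$ is the unique geodesic between its
endpoints, and is part of the unique geodesic between two rational points.
\end{enumerate}
We also use an elementary \emph{shift bound}. Adding deterministic numbers
$d_i$ with $\sum d_i^2\le C$ to independent Laplace variables changes
their law by a density whose moments of each positive or negative order
are bounded.

\smallskip\noindent\textbf{Organisation.}
Section~\ref{sec:coupling} defines $\alpha_n$ and deduces
Theorems~\ref{thm:main} and~\ref{thm:threshold} from three propositions.
Sections~\ref{sec:ties}--\ref{sec:second} carry out the four steps above.
Section~\ref{sec:painleve}, which does not depend on those steps, proves
Theorem~\ref{thm:painleve} and the smoothness of $M$.

\section{The effective strength and the main theorems}\label{sec:coupling}

\subsection{Gains}
A \emph{defect} is a field $W_v=\e_v\omega_v+\phi_v$, where
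$\e_v,\phi_v\ge0$ are deterministic, bounded and supported on finitely many
columns. Adding it to the weights gives passage times $T^W$ and
$W$-geodesics. The \emph{gain} $G^W=T^W-T$ satisfies
\begin{equation}\label{eq:gain}
 G^W(p,q)\le G^W(p,v)+G^W(v,q)
 \quad\text{if $v$ is on the $W$-geodesic from $p$ to $q$}.
\end{equation}
The reverse inequality holds if $v$ is on the unperturbed geodesic. Let
$X^W[s,t]$ be the largest gain between vertices in rows $[s,t]$. It
depends only on rows $[s,t)$, and is monotone and subadditive in the
interval. We omit the superscript for the slow bond
$W=\e\omega\1_{\{x=0\}}$. For powers of two $n,m\ge2$, put
\[
 A_n=n^{-1/3}\EE X[0,n],\qquad A_n^*=\max_{m\le n}A_m.
\]
Then $A_{2n}\le2A_n$, and $A_n$ is convex in $\e$.

\begin{lemma}\label{lem:moments}
For $p\ge1$, $\|X[0,n]\|_p\le C_pA_nn^{1/3}$. For $1/n\le\zeta\le1$,
\begin{equation}\label{eq:modulus}
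 \bigl\|\max\{X[s,t]:|s|,|t|\le n,\ 0\le t-s\le\zeta n\}\bigr\|_6
 \le C\zeta^{1/6}A_n^*n^{1/3}.
\end{equation}
\end{lemma}
\begin{proof}
We use Khasminskii's argument. Put $m=\EE X[0,n]$ and $\tau_0=0$, and let
$\tau_{i+1}$ be the first $t$ with $X[\tau_i,t]>2m$. Let $N$ count the
$i\ge1$ with $\tau_i\le n$. Independence of the rows and Markov's
inequality give $\PP(N\ge k)\le2^{-k}$. Subadditivity gives
$X[0,n]\le(N+1)(2m+D)$, where $D=\max_{0\le t<n}X[t,t+1]$. Since $D/\e$ is
a maximum of independent exponentials, $\|D\|_p\le C_p\EE D\le C_pm$. For
\eqref{eq:modulus}, cover by $C/\zeta$ intervals of length comparable to
$\zeta n$ and add sixth moments.
\end{proof}

\subsection{A stationary geodesic}\label{sec:measure}
The \emph{value} of a path from $p$ to $q$ is
$V(\pi)=F(p)-\omega_p+w(\pi)+B(q)$. Fix a strip of rows $[s,t)$ with $t-s$
even. Put $f=F(\cdot,s-1)$ and $g=B(\cdot,t)$, and extend both to
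$\ZZ+\frac12$ by their values at the nearest vertex. Then $S=f+g$ is a
Laplace random walk whose steps come alternately from $f$ and $g$.

The \emph{coordinates} of the strip are the steps of $S$, the weights in
the strip, the dual weights of $B$ above it and those of $F$ below it.
They are independent. Each weight and each increment of $F$ or $B$ is a
function of finitely many of them. When $s=t$ we speak of a \emph{cut}.
Then $\ZZ+\frac12$ indexes the edges from row $t-1$ to row $t$, and
$S(e)=V(e)$. The \emph{future} of a cut consists of $g$ and the dual
weights above it, and the \emph{past} is defined symmetrically.

The function $h(y)=1+y/2$ is harmonic for the Laplace walk killed below
zero. Hence there is a $\sigma$-finite measure $\mu$ on one-sided walks
such that, for events $\cA$ of the first $L$ steps,
\[
 \mu(\cA,\ \sup S\le y)=\EE\bigl[h(y-S_L);\ \cA,\ \max_{[0,L]}S\le y\bigr].
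\]
These formulas are consistent in $y$ because
$\PP(\max_{[0,L]}S\le y)\le Ch(y)/\sqrt L$. Under $\mu$, the first $L$
steps are independent Laplace variables and the remainder has law $\mu$.

Define $\bP$ by giving the two halves of $S$ the law $\mu\otimes\mu$ and
leaving the other coordinates unchanged. Thus \emph{any finite set of
coordinates has its original law under $\bP$, independently of the rest}.
Suppose that $Z\ge0$ and $y\ge\max_{[L_-,L_+]}S$ do not involve the steps
outside $[L_-,L_+]$. Then
\begin{equation}\label{eq:density}
 \bE[Z;\ \max S\le y]=\EE\bigl[Z\,h(y-S(L_-))\,h(y-S(L_+))\bigr].
\end{equation}
In particular, the maximiser $z^*$ of $S$ is distributed as counting
measure. Let $\QQ$ be the resulting probability law of the configuration
modulo horizontal translations. We also write $\QQ$ for its expectation.
Since $\PP(\max_{[0,r]}S\le0)\sim(\pi r)^{-1/2}$, \eqref{eq:density} gives
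\begin{equation}\label{eq:tail}
 \QQ\bigl(S(e)\ge\max S-\delta\text{ for some }|e-z^*|\ge r\bigr)
 \le C(1+\delta)/\sqrt r.
\end{equation}
The left side is asymptotic to $\delta/\sqrt{\pi r}$ when
$1\ll\delta\ll\sqrt r$. By \eqref{eq:density} and Donsker's theorem,
$(f,g)$ seen from $z^*$ converges under $\QQ$, in the units of \ref{I4}, to
$(-\cB-\cR,\cB-\cR)$.

\begin{lemma}\label{lem:consistent}
The measure $\bP$ does not depend on the strip. It is preserved when the
future of a cut is translated horizontally by an even integer and the past
is kept fixed.
\end{lemma}
\begin{proof}
In both cases we have two systems of coordinates, with walks $S,S'$. The
difference $S(e)-S'(e)$ depends on boundedly many coordinates near $e$ and
has exponential tails under $\PP$. Weight $\PP$ by
\[
 \1_{\{z\text{ maximises }S\text{ on }[-L,L]\}}\,
 h(S(z)-S(-L))\,h(S(z)-S(L)).
\]
On $[-L,L]$ this gives the first measure restricted to $\{z^*=z\}$. Do the
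same with $S'$ and a point $z'$. Under either weighted law, outside
probability $o_R(1)$ uniformly in $L$, both walks lie at least $|e|^{1/3}$
below their maxima and $|S(e)-S'(e)|\le|e|^{1/4}$, for all $R\le|e|\le L$.
This follows by summing \eqref{eq:tail} and \eqref{eq:density} over dyadic
windows. On this event, when both maximisers are as prescribed, the ratio
of the two weights tends to one as $L\to\infty$. The two measures therefore
agree on every local event intersected with the event that the maximisers
are $z$ and $z'$.
\end{proof}

It follows that $\bP$ is invariant under the translations and reflections
of $\mathbb V$. The maximum $\Phi$ of $S$ is the same at every cut, and the
maximising edges form a bi-infinite geodesic $\Gamma$. We write $\Gamma_t$
for its vertex on row $t$, and also for the column of that vertex. By mass
transport, $\QQ$ is stationary in time.

The \emph{deficit} of a path, edge or vertex is $\Phi-V$. The
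\emph{forward deficit} of a path from $p$ to $q$ is $B(p)-w(\pi)-B(q)$.

\subsection{Regularity near a nearly optimal path}
Use the strip $[-n,n)$, and write $\langle x\rangle=1+|x|/\ell$. Fix a small
$c_0>0$. Let $K^+$ be the least $K\ge1$ such that, for all $x,y$ and
$0\le s\le t\le n$,
\begin{equation}\label{eq:regular}
\begin{aligned}
 |g(x)-g(\tfrac12)|&\le K\langle x\rangle n^{1/3},\\
 T((x,s),(y,t))&\le2(t-s)-c_0(x-y)^2/n+K\langle x\rangle n^{1/3},\\
 T((0,s),(0,t))&\ge2(t-s)-Kn^{1/3}.
\end{aligned}
\end{equation}
Define $K^-$ in the same way from $f$ and rows $[-n,0]$, and put
$K=K_n=\max(K^-,K^+)$. For $\lambda\ge1$, let $\cE_\lambda$ be the event that
some vertex of $[-\lambda\ell,\lambda\ell]\times[-n,n]$ has deficit at most
$\lambda n^{1/3}$.

\begin{lemma}\label{lem:regular}
The following hold uniformly in $n$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Under $\PP$, every moment of $K$ is bounded.
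\item A path in rows $[-n,n]$ that visits $[-2\ell,2\ell]$ and has deficit at
most $\lambda n^{1/3}$ stays within $C(K+\sqrt\lambda)\ell$ of column $0$.
\item Let $\cA$ depend only on the weights in the strip and the steps of $S$
in $[-\lambda\ell,\lambda\ell]$. Then, for all $p,k\ge1$,
\[
 \bP(\cE_\lambda\cap\cA)\le C\lambda^2\ell\,\PP(\cA)^{1/4},\qquad
 \bP(\cE_\lambda,\ K\ge k)\le C_p\lambda^2\ell k^{-p}.
\]
\item On $\cE_\lambda$, the variables $z^*/\ell$ and $\Gamma_0/\ell$ are tight
under $\bP/\ell$. Under $\QQ$, the variables $(z^*-\Gamma_0)/\ell$ and
$(\Phi-\max S-4n)/n^{1/3}$ are tight.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first line of \eqref{eq:regular} is a random walk estimate. For the
third, split $[s,t]$ into dyadic intervals, at most two of each length, and
use \ref{I1}.

For the second line, confine $x$ and $y$ to given intervals of length
$\ell$. Choose a violating pair with $t$ minimal, and extend its path to the
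centre of the second interval on row $2n$. The rows used are independent of
this choice. With probability at least $1/2$, the extension therefore loses
at most $Cn^{1/3}$ relative to weight two per row. Then choose $s$ maximal
and extend back to row $-n$. This bounds the probability of a violation by
four times an upper tail in \ref{I1}. Sum over the intervals.

(b) Extend the path across the strip without changing its value. Let
$d\ell$ and $D\ell$ be its least and greatest distances from column $0$.
Cutting it at those points and at row $0$ gives
\begin{equation}\label{eq:key}
 V(\pi)\le S(\tfrac12)+4n+\bigl(CK(1+D)-c(D-d)^2\bigr)n^{1/3}.
\end{equation}
On the other hand, $\Phi\ge S(\frac12)+4n-2Kn^{1/3}$.

(c) Write $4n-K'n^{1/3}$ for the passage time across the strip between the
vertices in the even column nearest to $z^*$. Given $S$, the variable $K'$
obeys \ref{I1}. Also $\Phi\ge\max S+4n-K'n^{1/3}$. By \eqref{eq:key}, on
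$\cE_\lambda\cap\{K\vee K'\le k\}$,
\begin{equation}\label{eq:nearmax}
 \max S-S(\tfrac12)\le C\lambda k^2n^{1/3}.
\end{equation}
If $\cA'$ involves no steps outside $[-L,L]$, then \eqref{eq:density} and
Cauchy--Schwarz give
\[
 \bP\bigl(\cA',\ \max S-S(\tfrac12)\le y\bigr)\le C(y^2+L)\PP(\cA')^{1/2}.
\]
Apply this to violations of \eqref{eq:regular} in dyadic windows, and treat
$K'$ conditionally on $S$. We obtain
$\bP(\cE_\lambda,\ k/2<K\vee K'\le k)\le C_p\lambda^2\ell k^{-p}$, which proves
the second bound. For the first, split at $k=\PP(\cA)^{-1/16}$.

(d) By \eqref{eq:density}, for $y\ge1$,
$\bP(\max S-S(\frac12)\le y,\ |z^*|>r)\le Cy^3/\sqrt r$. Together with
\eqref{eq:nearmax}, this makes $z^*/\ell$ tight on $\cE_\lambda$. Restricting
to $\{|\Gamma_0|\le\ell\}$ and using \eqref{eq:key} gives the claims under
$\QQ$. These imply the claim for $\Gamma_0/\ell$.
\end{proof}

The same bounds give $\QQ[w(\Gamma|_{[-n,n]})]=4n+O(n^{1/3})$. By
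stationarity, $\QQ[\omega(\Gamma_0)]=2$.

\subsection{The effective strength}
For a perturbation $W$ supported on finitely many rows, let $\Phi^W$ be the
maximum of $V(\pi)+W(\pi)$ over paths spanning those rows. Let $U[s,t]$ be
$\Phi^W-\Phi$ for the slow bond restricted to rows $[s,t)$. Write
$G[s,t]=G(\Gamma_s,\Gamma_t)$. Then $0\le G[s,t]\le U[s,t]\le X[s,t]$. Define
\[
 \alpha_n=\bE U[0,n]/n,\qquad \alpha_n'=\bE G[0,n]/n.
\]
By superadditivity along $\Gamma$, $\alpha'_n$ is nondecreasing along powers
of two, and $2\e\le\alpha'_n\le\alpha_n$.

If $U[0,n]>0$, the perturbed optimal path contains a vertex of column $0$.
Re-optimising after the first such vertex shows that its deficit is at most
$X[0,n]$. Lemmas~\ref{lem:moments} and~\ref{lem:regular}(c) therefore give
\begin{equation}\label{eq:Umoments}
 \bE\bigl[U[0,n]^p\bigr]\le C_p\ell\,(A_nn^{1/3})^p\qquad\text{if }A_n\le1.
\end{equation}
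For fixed $n$, the ratio $U[0,n]/\e$ decreases as $\e\downarrow0$ to the
weight that $\Gamma$ collects from column $0$ in these rows. Hence
\begin{equation}\label{eq:start}
 \alpha_n/\e\longrightarrow2\qquad(\e\downarrow0,\ n\text{ fixed}).
\end{equation}

In the next two propositions $n$ is a power of two.

\begin{proposition}\label{prop:sup}
There are $\eta_0,C>0$ such that $A_n^*\le\eta_0$ implies
$A_n^*\le C\alpha'_n$.
\end{proposition}

\begin{proposition}\label{prop:flow}
The recursion \eqref{eq:flow} holds along every sequence of pairs $(n,\e)$
with $n\to\infty$ and $A_n^*\to0$.
\end{proposition}

\begin{proposition}\label{prop:positive}
We have $\beta>0$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:threshold},
assuming these propositions]
Put $\theta_c=1/(2\beta)=3\mathsf a/2$. Fix a small $\eta>0$, and let
$N_\eta(\e)$ be the first power of two $N$ with $A_N>\eta$.

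By Proposition~\ref{prop:flow}, there is $n_0$ such that
$1/\alpha_n-1/\alpha_{2n}\ge\beta/2$ for $n_0\le n<N_\eta$. So $N_\eta$ is
finite, and $\alpha_{N_\eta}\ge c\eta$ by Proposition~\ref{prop:sup}. The
same two facts show that, for each $\eta'>0$, only boundedly many of these
scales have $A_n^*\ge\eta'$. Thus all but boundedly many decrements are as
close as we wish to $\beta\log2$. With \eqref{eq:start}, as $\e\downarrow0$,
\begin{equation}\label{eq:solution}
 \e/\alpha_n=\tfrac12-\beta\e\log n+o(1)\quad\text{uniformly for }n\le N_\eta,
 \qquad \e\log N_\eta\to\theta_c.
\end{equation}
Proposition~\ref{prop:sup} now gives Theorem~\ref{thm:threshold}(i).
Subadditivity of $X$ gives $\Delta\le2A_nn^{-2/3}$ for every $n$. Taking
$n=N_\eta$ yields $\Delta\le e^{-(\mathsf a+o(1))/\e}$.

For the lower bound, fix $0<\sigma'<\sigma<1/2$. Put $\e_1=(1-\sigma)\e$,
$\e_2=(1-\sigma-\sigma')\e$ and $N=N_\eta(\e_1)$. By \eqref{eq:solution},
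$N<N_{\eta/2}(\e_2)$ for small $\e$. Convexity gives
\[
 A_N(\e)\ge\frac\sigma{\sigma'}\bigl(A_N(\e_1)-A_N(\e_2)\bigr)
 \ge\frac{\sigma\eta}{2\sigma'}.
\]
Take a perturbed geodesic realising $X[0,N]$. Keep its part between its
first and last weighted visits to column $0$, and join this part to $(0,0)$
and $(0,N)$. The last line of \eqref{eq:regular}, used three times, gives
\[
 \EE T^\e((0,0),(0,N))\ge2N+(A_N(\e)-C)N^{1/3}\ge2N+N^{1/3}
\]
if $\sigma'$ is small enough. Hence $\Delta\ge N^{-2/3}$, where
$\e\log N\to\theta_c/(1-\sigma)$. Letting $\sigma\downarrow0$ proves
Theorem~\ref{thm:main}, since $1/\e=1/(1-r)-1$. If $\theta>\theta_c$ and
$\sigma$ is small, then $N\le n^{1-c}$. Concatenating blocks of length $N$
proves Theorem~\ref{thm:threshold}(ii).
\end{proof}

\section{Near ties between disjoint paths}\label{sec:ties}

We work at the cut $0$. Let $\cN_\delta$ be the set of its edges with deficit
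at most $\delta$. For $r\ge2$ and $\sigma\ge1$, define three events.
\begin{itemize}[leftmargin=*]
\item $\Peak(r)$: the set $\cN_{10\sqrt r}$ meets $[-10r,10r]$.
\item $\Twin(r,\delta)$: the set $\cN_\delta$ meets $[-r,r]$ and has diameter
at least $\max(2,r/2)$.
\item $\Sep(r,\sigma)$: two infinite paths start from $[-10r,10r]\times\{0\}$,
have forward deficits at most $\sqrt r$, and are disjoint for as long as both
remain in $[-\sigma r,\sigma r]\times[0,(\sigma r)^{3/2}]$.
\end{itemize}
The last event depends only on the future. By \eqref{eq:density},
$\bP(\Peak(r))\le Cr$.

\begin{lemma}[Twin peaks]\label{lem:twin}
Let $\delta\le\sqrt r$, and let $\cA$ depend only on the past or only on the
future. Then
\[
 \bP(\Twin(r,\delta)\cap\cA)\le C\delta r^{-1/2}\,\bP(\Peak(r)\cap\cA).
\]
\end{lemma}
\begin{proof}
Suppose $\cA$ is a future event. On $\Twin$, there are two points of
$\cN_\delta$ at distance at least $\max(2,r/2)$, one of them in $[-3r,3r]$.
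Say it is the left one. They are separated by one of boundedly many
deterministic intervals $I\subset[-4r,4r]$ of length at least $\max(2,r/8)$.
Let $m_-$ and $m_+$ be the maxima of $S$ on the two sides of $I$, endpoints
included. Then $|m_+-m_-|\le\delta$, and $S\ge m_--\delta$ at some point of
$[-3r,3r]$ to the left of $I$.

Condition on every coordinate except the steps of $f$ in $I$. This determines
$\cA$ and the second property, and $m_+-m_-$ is a constant plus the sum of
those steps. The sum has a symmetric unimodal density that is comparable to
$r^{-1/2}$ on $[-2\sqrt r,2\sqrt r]$. So the conditional probability of
$|m_+-m_-|\le\delta$ is at most $C\delta r^{-1/2}$ times that of
$|m_+-m_-|\le3\sqrt r$. The latter event and the second property together
imply $\Peak(r)$.
\end{proof}

\begin{lemma}[Separation]\label{lem:sep}
We have $\bP(\Peak(r)\cap\Sep(r,\sigma))\le Cr\sigma^{-2/3}$.
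\end{lemma}
\begin{proof}
We may take $\sigma$ large. Put $I=[-11r,11r]$, $\Lambda=\sigma^{1/20}\sqrt r$
and $u=(\sigma^{9/10}r)^{3/2}$. By \eqref{eq:density} and
Lemma~\ref{lem:regular}(c), we may assume that $f$ and $g$ oscillate by at
most $\Lambda$ on $I$ and that $K_u\le\sigma^{1/20}$. The two paths then have
deficit at most $3\Lambda\le u^{1/3}$. By Lemma~\ref{lem:regular}(b) they stay
in the box, and so are disjoint, through row $u$. Call them $\pi<\pi'$.

\emph{A dual path.} By \ref{I2}, $-B$ is the last passage profile of the dual
weights with initial condition $-g$. Build a dual path $\gamma$ downwards from
row $u+1$, keeping $\pi_{t-1}<\gamma_t<\pi'_{t-1}$ for $t\ge1$. At each step
take the predecessor with smaller $B$, unless this constraint forbids it. If
it is forbidden, the other predecessor is allowed. In that case $\pi$ or
$\pi'$ stepped to the one of the same two vertices with smaller $B$, and lost
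exactly what $\gamma$ now loses. Thus $\gamma_0\in I$, and $\gamma$ is within
$2\sqrt r$ of the dual optimum to its endpoint.

\emph{Negative correlation.} Let $\tilde g$ be $g$ with its steps in $I$ set
to zero. Let $\cA$ be the event that some dual path from $I$ to row $u+1$ is
within $2\Lambda$ of optimal for the initial condition $-\tilde g$. We have
shown that $\cA$ occurs. It depends on the dual weights and on finitely many
steps of $g$ outside $I$. It is increasing in these steps, read away from
$I$, whereas $\Peak(r)$ is decreasing in them. Harris's inequality gives
$\bP(\Peak(r)\cap\cA)\le Cr\,\PP(\cA)$.

\emph{The probability of $\cA$.} On $\cA$, some dual path from $I$ is within
$3\Lambda$ of optimal for $-g$, unless $g$ oscillates by more than $\Lambda$ on
$I$. Add to $-g$ a trapezoid equal to $4\Lambda$ on $I$ and supported in
$[-\Lambda^2,\Lambda^2]$. Then some optimal dual path starts at a point $z$ of
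this support. Optimal dual paths and forward geodesics do not cross, so the
forward geodesics from $(z\pm1,-1)$ stay disjoint for $u$ rows. By \ref{I3},
the shift bound and H\"older's inequality,
$\PP(\cA)\le C(\Lambda^2u^{-2/3})^{9/10}=C\sigma^{-0.72}$.
\end{proof}

Let $\mathcal U=\{(x,t):|x|\le|t|^{2/3}\}$. Define $\Tie(\delta)$ by two
requirements. First, $\cN_\delta$ has diameter at least two. Second, two
disjoint paths with forward deficits at most $\delta$ run from upper ends of
edges in $\cN_\delta$ to a common row $t\le n$, and one of them ends in
$\mathcal U$.

\begin{proposition}\label{prop:tie}
Let $\cA$ depend only on the weights in rows $[-n,0)$, or only on those in
rows $[0,n)$. For $\theta>0$,
\[
 \bP(\Tie(\theta n^{1/3})\cap\cA)\le C\ell\,\theta(1+\theta)\PP(\cA)^c.
\]
\end{proposition}
\begin{proof}
Put $\delta=\theta n^{1/3}$. The path ending in $\mathcal U$ has deficit at
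most $2\delta$. So Lemma~\ref{lem:regular}(c) handles $\theta\ge1$.

Let $\theta<1$, and let $e\in\cN_\delta$ be the edge from which that path
starts. Decompose according to the dyadic $k$ with $k\le K<2k$, the least
dyadic $r\ge\max\{\delta^2,\min(\operatorname{diam}\cN_\delta,\ell)\}$, and an
integer $j$ with $|e-jr|\le r$. Lemma~\ref{lem:regular}(b) gives
$|j|\le Ck\ell/r$.

A subscript $j$ will denote translation by $jr$. The event $\Peak_j(r)$
occurs, and either $r\le2\delta^2$ or $\Twin_j(r,\delta)$ occurs. In both cases
the intersection of this piece with a past or future event $\cA'$ has measure
at most
\[
 C\delta r^{-1/2}\,\bP(\Peak_j(r)\cap\cA').
\]
If $r<\ell$ and $|j|\ge3$, then $\Sep_j(r,|j|/3)$ also occurs, because its box
misses $\mathcal U$. We take for $\cA'$ this event, or $\cA$, or
$\{K^\pm\ge k\}$. Apply Lemma~\ref{lem:sep} to the first choice. Apply
Lemma~\ref{lem:regular}(c) to the others, using $\Peak_j(r)\subset\cE_{Ck}$.
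Summing over $j$ bounds the contribution of $(k,r)$ by
\[
 C_p\theta\ell k^3\min\bigl\{(r/\ell)^{1/6},\ (\ell/r)^{3/2}\PP(\cA)^{1/4},\
 (\ell/r)^{3/2}k^{-p}\bigr\}.
\]
Bound the minimum by the geometric mean with weights $0.98,0.01,0.01$. For
large $p$ the result is summable over dyadic $k$ and $r\le2\ell$.
\end{proof}

Let $W$ be a defect supported in $\mathcal U$ and in rows $[-n,n)$, and
vanishing on row $-1$. Let $W_-$ and $W_+$ be its parts below and above the
cut. Their \emph{interaction} is
\[
 \Psi^W=\Phi^W-\Phi^{W_-}-\Phi^{W_+}+\Phi.
\]
The two parts increase $f$ and $g$ by functions $H^-$ and $H^+$, with
$0\le H^-\le X^W[-n,0]$ and $0\le H^+\le X^W[0,n]$. Thus
\begin{equation}\label{eq:Psi}
 \Psi^W=\max(S+H^-+H^+)-\max(S+H^-)-\max(S+H^+)+\max S.
\end{equation}

\begin{lemma}\label{lem:interaction}
If $\delta\ge X^W[-n,0]+X^W[0,n]$, then $|\Psi^W|\le\delta\1_{\Tie(\delta)}$.
Consequently,
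\begin{equation}\label{eq:apriori}
 |\alpha_{2n}-\alpha_n|\le CA_n^2\qquad\text{if }A_n\le1.
\end{equation}
\end{lemma}
\begin{proof}
All four maxima in \eqref{eq:Psi} are attained in $\cN_\delta$, and
$|\Psi^W|\le\delta$. If $\Psi^W\ne0$, neither $H^-$ nor $H^+$ is constant on
$\cN_\delta$. In particular, its diameter is at least two.

Choose upper ends $p,p'$ with $H^+(p)>H^+(p')$. Follow the perturbed optimal
path from $p$ to its first vertex $v$ in the support of $W$. This path has
forward deficit $H^+(v)-H^+(p)\le\delta$. It is disjoint from the forward
geodesic of $p'$, since otherwise exchanging their continuations would give
$H^+(p')\ge H^+(p)$. Hence $\Tie(\delta)$ occurs.

For the slow bond, stationarity gives
\begin{equation}\label{eq:PsiMean}
 \bE\Psi=2n(\alpha_{2n}-\alpha_n).
\end{equation}
Split according to the dyadic size of $\max(X[-n,0],X[0,n])/(A_nn^{1/3})$,
and apply Proposition~\ref{prop:tie} and Lemma~\ref{lem:moments}. This gives
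$\bE|\Psi|\le CA_n^2n$.
\end{proof}

\section{From the stationary geodesic to all geodesics}\label{sec:transfer}

In this section $n\to\infty$, and $W=W_n$ is a defect supported in
$|x|\le\ell$ with $X^W[-2n,2n]=o(n^{1/3})$ in probability. A sequence of events
is \emph{negligible} if, for each $\lambda$, its intersection with
$\cE_\lambda$ has $\bP$-measure $o(\ell)$. By Lemma~\ref{lem:regular}, events of
the strip weights with $\PP$-probability $o(1)$ are negligible. So are
horizontally invariant events with $\QQ$-probability $o(1)$.

\begin{lemma}[Nearby geodesics meet]\label{lem:meet}
For each $\zeta>0$ there is $\kappa>0$ such that, for large $n$, the following
has $\PP$-probability at least $1-\zeta$. Let $\pi,\pi'$ be any geodesic and any
$W$-geodesic, in either order, with the endpoints of $\pi$ in
$[-\ell/\zeta,\ell/\zeta]\times[-2n,2n]$. Suppose that $\pi$ extends at least
$\zeta n$ rows beyond each end of $\pi'$, and is within $\kappa\ell$ of $\pi'$ on
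the first and last rows of $\pi'$. Then the paths meet in every interval of
$\zeta n$ rows of $\pi'$.
\end{lemma}
\begin{proof}
We use the units of \ref{I4}. First let $\gamma_n$ be the geodesic between two
fixed rational points, and let $[s,t]$ be a rational interval of its lifetime.
Consider the event that some path on $[s,t]$ avoids $\gamma_n$, is within $\rho$
of it at $j+1$ equally spaced times, and has centred $W$-weight at least $-k$.

Given the weights on a path $\gamma$, the event $\{\gamma_n=\gamma\}$ is
decreasing in the other weights, and our event is increasing in them. By
Harris's inequality, we may bound our event in an environment independent of
$\gamma_n$. There the defect adds $o(1)$ to each of the $j$ passage times. As
$n\to\infty$ and then $\rho\to0$, the probability is therefore at most that of
\[
 ((t-s)/j)^{1/3}(\xi_1+\dots+\xi_j)\ge-k,
\]
with $\xi_i$ independent GUE Tracy--Widom variables. Their mean is negative,
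so this probability tends to zero as $j\to\infty$.

Suppose now that the lemma fails along a sequence with $\kappa\to0$. Pass to a
subsequence and a Skorokhod coupling in which the passage times, the constants
in \eqref{eq:regular}, and the countably many indicators above converge almost
surely. With positive probability, there are violating pairs $\pi,\pi'$ for
infinitely many $n$.

By \eqref{eq:regular} their positions are bounded. So along a further
subsequence the endpoints of $\pi'$ converge to interior points of a geodesic
of $\cL$. By \ref{I5}, these points are joined by a unique geodesic, which is
part of a rational geodesic. At each intermediate time, $\pi$, $\pi'$ and the
corresponding $\gamma_n$ all converge to it. By the first part of the proof,
both $\pi$ and $\pi'$ eventually meet $\gamma_n$ in each rational subinterval.
The unperturbed one of the two coincides with $\gamma_n$ between such meetings.
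Hence $\pi$ and $\pi'$ meet in every interval of length $\zeta$, a
contradiction.
\end{proof}

\begin{proposition}[Transfer]\label{prop:transfer}
Suppose that each geodesic is declared good or bad by a rule that uses only
the weights in its rows. Suppose also that, outside a negligible event, every
segment of $\Gamma|_{[0,n]}$ is good. Then, for each $\zeta>0$, the following
has $\PP$-probability tending to one. Every $W$-geodesic with endpoints in
$[-2\ell,2\ell]\times[0,n]$ and at least $4\zeta n$ rows contains two vertices,
within $\zeta n$ rows of its respective ends, that are joined by a good
geodesic.
\end{proposition}
\begin{proof}
Such paths stay in a window of order $\ell$, by \eqref{eq:regular} and
\ref{I4}. By Lemma~\ref{lem:meet} and a finite grid, it suffices to prove the
following. Fix, on the macroscopic scale, rows $s<t$ and intervals $I,I'$.
Then, with probability tending to one, some geodesic from $I\times\{s\}$ to
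$I'\times\{t\}$ has only good segments.

Let $\cA$ be the contrary event, and suppose that $\PP(\cA)\ge c$ along a
subsequence. In the coordinates of the strip $[s,t)$, the event $\cA$ is
independent of $f$ and $g$. Hence $\bP(\cA,|z^*|\le\ell)\ge c\ell$. By
Lemma~\ref{lem:regular}, on at least half of this event the best path between
the midpoints of $I$ and $I'$ has deficit at most $Cn^{1/3}$.

Add tents of height $2Cn^{1/3}$ to $f$ inside $I$ and to $g$ inside $I'$. This
forces $\Gamma$ through both intervals. It leaves the strip weights unchanged,
so $\Gamma$ now has a bad segment. By the shift bound and \eqref{eq:density},
the shifted configurations have measure at least $c'\ell$. They lie in a fixed
$\cE_\lambda$, which contradicts the hypothesis.
\end{proof}

When we apply this proposition, we first cut a $W$-geodesic down to the part
from its first visit to the support of $W$ to the step after its last visit.
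This does not decrease its gain, and it places the endpoints in
$[-2\ell,2\ell]$.

\begin{proof}[Proof of Proposition~\ref{prop:sup}]
Otherwise there is a sequence with $A_n^*\to0$ and $\alpha'_n=o(A_n^*)$. Since
$\alpha'$ is monotone, we may assume that $A_n=A_n^*$. The bounds
$\alpha'_n\ge2\e$ and $A_n\le\e n^{2/3}$ force $n\to\infty$.

Call a geodesic good if the gain between its endpoints is at most
$(\alpha'_nA_n)^{1/2}n^{1/3}$. Markov's inequality for $G[0,n]$ verifies the
hypothesis of Proposition~\ref{prop:transfer}. Its conclusion, with
\eqref{eq:gain} and \eqref{eq:modulus}, gives $X[0,n]=o(A_nn^{1/3})$ in
probability. By Lemma~\ref{lem:moments} the same holds in mean, which
contradicts the definition of $A_n$.
\end{proof}

\section{Replacing the slow bond by a smooth potential}\label{sec:lln}

Fix a sequence as in Proposition~\ref{prop:flow}. By \eqref{eq:Umoments} and
Proposition~\ref{prop:sup}, $\alpha_n\asymp A_n^*$. We measure gains in the unit
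$\fu=\alpha_nn^{1/3}$. By \eqref{eq:apriori}, $\alpha_{2^{-j}n}\sim\alpha_n$ for
each fixed $j$. A superscript $x\in2\ZZ$ means that the slow bond has been moved
to column $x$.

\subsection{Gains along the stationary geodesic}

\begin{lemma}[Additivity]\label{lem:add}
Let $0\le s<m<t\le n$ be fixed multiples of $n$. Then $U[s,t]$, $G[s,t]$ and
$G[s,m]+G[m,t]$ differ by $o(\fu)$ in every $L^p(\bP/\ell)$.
\end{lemma}
\begin{proof}
The three quantities are listed in decreasing order. The endpoints of the
optimal path for $U[s,t]$ have deficit $o(n^{1/3})$. By \eqref{eq:tail} they
are within $o(\ell)$ of $\Gamma$, outside a negligible event. By
Lemma~\ref{lem:meet}, this path meets $\Gamma$ near row $s$, near row $t$, and on
each side of row $m$ close to it. Cut it at these four points. The two long
pieces gain at most $G[s,m]$ and $G[m,t]$, and \eqref{eq:modulus} bounds the
three short ones. Uniform integrability follows as in \eqref{eq:Umoments}.
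\end{proof}

Put $Y[s,t]=2\sum_{x\in2\ZZ}G^x[s,t]$, so that $\QQ Y[s,t]=\bE G[s,t]$. If
$G[0,n]>0$, a path from $\Gamma_0$ with deficit at most $X[0,n]$ reaches column
$0$. Lemma~\ref{lem:regular}(b,c) therefore gives, for all $k\ge0$ and $p\ge1$,
\begin{equation}\label{eq:columns}
 \QQ\sum_x\langle x-\Gamma_0\rangle^kG^x[0,n]^p\le C_{k,p}\,\ell\,\fu^p.
\end{equation}
The same bound holds at smaller scales. By H\"older's inequality,
$\|Y[s,t]\|_{L^p(\QQ)}\le C_p\alpha_n(t-s)$ for $t-s\le n$.

\begin{lemma}[Law of large numbers]\label{lem:lln}
For fixed $t\in[0,1]$, $Y[0,tn]/(\alpha_nn)\to t$ in $L^2(\QQ)$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which these variables converge in law to a process
$\mathcal Y_t$, jointly with the profiles at cut $0$, which converge to a pair
$(\cB,\cR)$. By Lemma~\ref{lem:add} and the moment bound, $\mathcal Y$ has
stationary increments, mean $t$, and a Lipschitz variance. It suffices to show
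that the variance has right derivative zero. This will follow from
\begin{equation}\label{eq:cov}
 \lim_{u\downarrow0}\limsup_{n\to\infty}
 \Bigl|\Cov_\QQ\Bigl(\frac{Y[-un,0]}{\alpha_nun},
 \frac{Y[0,tn]}{\alpha_nn}\Bigr)\Bigr|=0,
\end{equation}
where $u$ runs through negative powers of two.

Use the coordinates of the strip $[-un,0)$. Define $Y'$ like $Y[0,tn]$, but
along the forward geodesic from the vertex of row $0$ nearest to $z^*$. By
Lemma~\ref{lem:regular}(d), this vertex is within order $(un)^{2/3}$ of
$\Gamma_0$. By Lemma~\ref{lem:sep}, the two geodesics merge within $o_u(1)n$
rows with probability $1-o_u(1)$. By Lemma~\ref{lem:add}, we may therefore
replace $Y[0,tn]$ by $Y'$. Now $Y'$ does not depend on the strip weights, and
$(f,g,Y')$ has the same law as the corresponding triple at cut $0$. So we may
also replace the first variable in \eqref{eq:cov} by its conditional mean $\xi$
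given $(f,g)$.

We claim that $\xi$ is within any prescribed $\eta$, in $L^2$, of a function of
finitely many rounded increments of $f$ and $g$ around $z^*$. These are measured
in the units of scale $un$, and their number and precision depend only on
$\eta$. To see this, take two conditionally independent samples of $(f,g)$ with
the same rounded increments. Centre each at the even integer nearest to its
maximiser, and use the same strip weights for both. With high probability the
profiles are uniformly close on a window that contains both geodesics. Each
geodesic then has small deficit for the other pair of profiles. By
\eqref{eq:tail} their endpoints are close, and by Lemma~\ref{lem:meet} with
$W=0$ they coincide except near the ends. Lemma~\ref{lem:add} and the moment
bound show that the two values of $Y$ are close in $L^2$. This proves the claim.

The upper limit over $n$ in \eqref{eq:cov} is thus at most
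$o_u(1)+C\eta+C\|\EE[\mathcal Y_t\mid\mathcal G_u]-t\|_2$. Here $\mathcal G_u$
is generated by $(\cB,\cR)$ on $[-C_\eta u^{2/3},C_\eta u^{2/3}]$. The last term
tends to zero by Blumenthal's zero--one law.
\end{proof}

\begin{lemma}[Moving the column]\label{lem:move}
If $x=o(\ell)$ and $0\le s<t\le n$ are fixed multiples of $n$, then
$G^x[s,t]-G[s,t]=o(\fu)$ in $L^2(\bP/\ell)$.
\end{lemma}
\begin{proof}
Split $[s,t]$ into $N$ equal blocks, with gains $G_i^x$, and put
$D_i=G_i^x-G_i^0$. By Lemma~\ref{lem:add}, it suffices to bound
$\bE(\sum_iD_i)^2$. By \eqref{eq:Umoments}, the terms with $|i-j|\le1$ contribute
at most $CN^{-1/3}\ell\fu^2$.

For $j\ge i+2$, choose a cut midway between the two blocks. Let $\Theta$
translate its future by $x$. It preserves $\bP$ by Lemma~\ref{lem:consistent}.
With $\QQ$-probability tending to one, \eqref{eq:density} gives
\[
 |g(e)-g(e-x)|\le o(1)\langle e-z^*\rangle^{1/4}n^{1/3}\qquad\text{for all }e.
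\]
Summing \eqref{eq:tail} over dyadic windows shows that $\Theta$ moves the
maximiser by $o(\ell)$. By Lemma~\ref{lem:sep} and its time reversal, the new
geodesic equals the old one in block $i$, and equals its translate in block $j$.
Outside a negligible event, therefore, $(G_i^yG_j^x)\circ\Theta=G_i^yG_j^0$ for
$y\in\{0,x\}$. Uniform integrability follows from \eqref{eq:columns}. Hence
$\bE[D_iD_j]=o(\ell\fu^2)$. Now let $N\to\infty$.
\end{proof}

\subsection{A uniform comparison}
Fix a smooth even probability density $\phi$ supported in $[-1,1]$. For
$\kappa\in(0,1)$, put $\phi_\kappa(y)=\kappa^{-1}\phi(y/\kappa)$ and
\[
 \widetilde W(x,t)=\alpha_n\ell^{-1}\phi_\kappa(x/\ell)\,
 \1_{\{\kappa^{3/2}n\le|t|<n\}}.
\]
This defect is supported in $\mathcal U$. We mark its gains with a tilde.

\begin{proposition}\label{prop:smooth}
Let $\kappa\to0$ sufficiently slowly. Then
$\|\widetilde X[0,n]\|_p\le C_p\fu$, and $\sup|G-\widetilde G|=o(\fu)$ in
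$\PP$-probability, where the supremum is over all pairs in rows $[0,n]$. The
same holds in rows $[-n,0]$.
\end{proposition}
\begin{proof}
First fix $\kappa$. Then $\widetilde X[s,t]\le C_\kappa\fu(t-s)/n$
deterministically. Let $\overline G$ and $\overline X$ be the sums of $G^x$ and
$X^x$ over even $x$ with weights $2\ell^{-1}\phi_\kappa(x/\ell)$. We claim that,
outside a negligible event,
\begin{equation}\label{eq:along}
 \widetilde G[s,t]=\widetilde W(\Gamma|_{[s,t]})+o(\fu)=\overline G[s,t]+o(\fu)
 \qquad(\kappa^{3/2}n\le s\le t\le n).
\end{equation}
The first equality holds because, by \eqref{eq:tail}, every path of deficit
$o(n^{1/3})$ is within $o(\ell)$ of $\Gamma$ on all but $o(n)$ rows. For the
second, use Lemma~\ref{lem:add} to split into blocks of length $un$. In each
block, replace $\phi_\kappa(x/\ell)$ by its value at the starting column of
$\Gamma$. By \eqref{eq:columns} at scale $un$, the total error has $\QQ$-mean at
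most $C_\kappa u^{2/3}\fu$. Apply Lemma~\ref{lem:lln} to each block and let
$u\downarrow0$. Monotonicity in $[s,t]$ makes \eqref{eq:along} uniform.

Apply Proposition~\ref{prop:transfer} to $\widetilde W$, calling a geodesic good
if $\widetilde G\le\overline G+o(\fu)$ between its endpoints. We obtain
$\widetilde X[s,t]\le\overline X[s,t]+o(\fu)$ in probability, uniformly in $s,t$.
By the deterministic bound, the error is $o(\fu)$ in every $L^p$. Hence
$\widetilde X$ satisfies both bounds of Lemma~\ref{lem:moments}, for fixed $p$
and $\zeta$ and large $n$, with constants independent of $\kappa$.

Now let $\kappa\to0$ slowly. Lemma~\ref{lem:move}, \eqref{eq:along} and
\eqref{eq:modulus} give $\widetilde G=G+o(\fu)$ on all segments of
$\Gamma|_{[0,n]}$, outside a negligible event. Take this as the definition of
good. Proposition~\ref{prop:transfer} for the slow bond, with \eqref{eq:gain}
and \eqref{eq:modulus}, lets us reroute any perturbed geodesic to obtain
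$T^{\widetilde W}\ge T^\e-o(\fu)$ uniformly. The same argument for
$\widetilde W$ gives the reverse inequality. Rows $[-n,0]$ are treated in the
same way.
\end{proof}

\section{The second-order term}\label{sec:second}

\subsection{Smooth potentials}
For $\varphi\in C_c^\infty(\RR)$ and $t>0$, put
\[
 \chi_\varphi(t)=\frac1{8t}\int\varphi(x)\,M''\Bigl(\frac{x}{2t^{2/3}}\Bigr)dx.
\]
From \eqref{eq:M}, $|M(x)|\le C(1+\sqrt{|x|})$. Two integrations by parts show
that $\chi_\varphi$ is bounded near $t=0$.

\begin{proposition}\label{prop:second}
Let $\phi\in C_c^\infty(\RR)$ have any sign, and let $\mathcal I$ be a finite
union of bounded intervals. Put
$W(x,t)=\lambda\ell^{-1}\phi(x/\ell)\1_{\{t/n\in\mathcal I\}}$ and
$\varphi(x)=\int\phi(y)\phi(x+y)\,dy$. As $n\to\infty$ and $\lambda\to0$,
\[
 \bE\bigl[\Phi^W-\Phi-W(\Gamma)\bigr]=\lambda^2n\Bigl(
 \iint_{s<t,\ s,t\in\mathcal I}\chi_\varphi(t-s)\,ds\,dt+o(1)\Bigr).
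\]
\end{proposition}
\begin{proof}
Write $W_t=W(\cdot,t)$. Switch the rows on continuously, one at a time, from the
bottom up. This expresses $\Phi^W-\Phi$ as a sum over $t$ of averages of
$W_t(\Gamma'_t)$, where $\Gamma'$ denotes the current optimal path.

To compare $W_t(\Gamma'_t)$ with $W_t(\Gamma_t)$, switch the rows $s\le t$ off
again, also from the bottom up. While row $s$ is changing, all lower rows are
unperturbed. Its perturbation is therefore a deterministic shift of the walk
$f=F(\cdot,s)$. The derivative of the likelihood ratio of this shift is
\[
 Z_s=\tfrac12\sum_x\sgn(\nabla f(x))\,\nabla W_s(x),
\]
where $\nabla$ is the difference between adjacent vertices of the row. The
required expectation is thus a sum over $s\le t$ of averages of
$\bE[Z_sW_t(\Gamma'_t)]$, with weight one if $s<t$ and weight $1/2$ if $s=t$.

Under $\PP$, every $L^p$ norm of $Z_s$ is $O(\lambda/n)$. Every $\Gamma'$ has
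deficit $O(\lambda n^{1/3})$. By Lemma~\ref{lem:regular}(c), in a strip starting
at row $s+1$, each term is $O(\lambda^2/n)$. By \eqref{eq:tail}, replacing
$\Gamma'$ by $\Gamma$ changes it by $o(\lambda^2/n)$. It remains to evaluate
$\bE[Z_sW_t(\Gamma_t)]$ when $(t-s)/n\to\tau>0$.

For a Laplace step $\xi$, which has variance $8$, the variable
$\frac12\sgn\xi-\xi/8$ is centred and uncorrelated with $\xi$. By Donsker's
theorem and \eqref{eq:density}, its contribution to $nZ_s/\lambda$ converges to a
centred Gaussian that is independent of the limiting profiles and passage times.
By \ref{I4} and \eqref{eq:tail}, $\Gamma_t/\ell$ converges to a function of the
latter. So we may replace $\frac12\sgn(\nabla f)$ by $\frac18\nabla f$. Translate
$\Gamma_t$ to the origin and sum by parts. Since vertices in a row are two units
apart,
\[
 \bE[Z_sW_t(\Gamma_t)]=\frac{\lambda^2}{4\ell^2}\,
 \QQ\int\varphi''(y)\bigl(-F(\Gamma_t+\ell y,s)\bigr)dy+o(\lambda^2/n).
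\]

Finally, use the coordinates of cut $t$. By \ref{I2}, $-F(\cdot,s)$ is a last
passage profile in independent dual weights, started from $-F(\cdot,t-1)$. Under
$\QQ$, this initial condition converges to $\cB+\cR$. Apply \ref{I4}, with
localisation and uniform integrability supplied by Lemma~\ref{lem:regular}. In
the integral we may then replace $-F(\Gamma_t+\ell y,s)$ by
$2(\tau n)^{1/3}M(y/(2\tau^{2/3}))$. The result is
$\lambda^2\chi_\varphi(\tau)/n$.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Let $\kappa\to0$ slowly, and write $\widetilde\Psi=\Psi^{\widetilde W}$. Let $Z$
be the larger of the two suprema in Proposition~\ref{prop:smooth}. Let $\delta$
be the sum of the largest gains of both defects in both half strips. By
\eqref{eq:Psi} and Lemma~\ref{lem:interaction},
\[
 |\Psi-\widetilde\Psi|\le4Z\,\1_{\Tie(\delta)},\qquad Z\le\delta.
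\]
Each of the events $\{Z>\eta\fu\}$ and $\{\delta>k\fu/2\}$ is contained in a union
of unlikely events determined by one half strip. For $k\ge1$ and $\eta>0$,
Propositions~\ref{prop:tie} and~\ref{prop:smooth} give
\[
 \bP(\Tie(k\fu),\ \delta>k\fu/2)\le C\ell\alpha_nk^{-2},\qquad
 \bP(\Tie(k\fu),\ Z>\eta\fu)=o(\ell\alpha_n).
\]
Also $\bP(\Tie(\fu))\le C\ell\alpha_n$. Summing over dyadic $k$ and letting
$\eta\downarrow0$, we obtain $\bE|\Psi-\widetilde\Psi|=o(\alpha_n^2n)$.

Apply Proposition~\ref{prop:second} to $\widetilde W$ and to its two halves. The
linear terms cancel, and only the pairs of rows on opposite sides of the cut
remain. As $\kappa\to0$, the function $\chi_\varphi(t)$ tends to $\beta/t$, and is
bounded by $C/t$ for $t\ge\kappa^{3/2}$. Hence
\[
 \frac{\bE\widetilde\Psi}{\alpha_n^2n}\longrightarrow
 \int_0^1\!\!\int_0^1\frac{\beta}{s+t}\,ds\,dt=2\beta\log2.
\]
Now \eqref{eq:PsiMean} gives \eqref{eq:flow}.
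\end{proof}

\subsection{Positivity}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
In Proposition~\ref{prop:second}, take $\phi\not\equiv0$ with $\int\phi=0$, and
$\mathcal I=[0,2N]$. Then $\varphi=(x\psi)'$ for some $\psi\in C_c^\infty$, and
\[
 \int\psi=-\int\varphi(x)\log|x|\,dx>0,
\]
since this is the logarithmic energy of $\phi$. Integration by parts gives
$\chi_\varphi(t)=\frac32\frac d{dt}(t\chi_\psi(t))$. Therefore
$\int_0^\infty\chi_\varphi=\frac32\beta\int\psi$. It suffices to prove, with $c$
independent of $N$, that
\begin{equation}\label{eq:extensive}
 \bE[\Phi^W-\Phi-W(\Gamma)]\ge cN\lambda^2n
\end{equation}
as $n\to\infty$ and $\lambda\downarrow0$ slowly. We may modify $\Gamma$ separately
in each of $N$ blocks of length $2n$, keeping its endpoints in each block. So it
is enough to gain $c\lambda^2n$ in one block, which we translate to $[-n,n]$.

Put $r=\kappa\ell$ and $\delta=\theta\lambda n^{1/3}$, with $\kappa,\theta$ small
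and fixed. Consider the event that $|z^*|\le r$ and that the edge
$e\in\cN_\delta$ farthest from $z^*$ is at a distance in $[r,2r]$. By the
asymptotic form of \eqref{eq:tail}, it has measure at least $c\delta\sqrt r$.

Remove from it $\Sep(r,1/\kappa)$ and its time reversal. By
Lemmas~\ref{lem:twin} and~\ref{lem:sep}, this costs at most
$C\kappa^{2/3}\delta\sqrt r$. Remove also the future event that some forward
geodesic from $[-10r,10r]$ moves by $r/4$ within $(\zeta r)^{3/2}$ rows. Apply
Lemma~\ref{lem:regular}(b,c) at that scale to $C/\zeta$ translates, bounding the
oscillation of $S$ by \eqref{eq:density}. With Lemma~\ref{lem:twin}, this shows
that the cost is $o_\zeta(1)\delta\sqrt r$. Fix $\kappa$ and $\zeta$ so that half
of the measure remains.

Extend $e$ by its forward and backward geodesics to a path $\gamma$. With
$\QQ$-probability at least $c\theta\lambda$, where $c$ does not depend on
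$\theta$, this path has the following properties. It has the same endpoints as
$\Gamma$ and deficit at most $\delta$. It lies on one side of $\Gamma$. The region
between them is within $2\ell$ of $\Gamma_0$ and has area at least $c\ell n$.

When the configuration is translated so that $\Gamma_0=y\ell$,
\[
 W(\gamma)-W(\Gamma|_{[-n,n]})=\pm\lambda n^{1/3}\int\phi'(x+y)\,m(dx).
\]
Here $m$ is a positive measure on $[-2,2]$ with mass in $[c,C]$, the projection of
that region. This function of $y$ has integral zero. It is not identically zero,
because its Fourier transform is a product of nonzero entire functions. By
compactness of the set of such measures, its positive part has integral at least
$c'\lambda n^{1/3}$. Take $\theta$ much smaller than $c'$, and switch to $\gamma$
whenever that is profitable. Summing over translations gives a gain of at least
$c\theta\lambda\cdot\ell\cdot\lambda n^{1/3}$. This proves \eqref{eq:extensive}.
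\end{proof}

\section{Evaluation of the constant}\label{sec:painleve}

Let $\mathsf f(s,w)$ and $\mathsf g(s,w)$ be the entire functions of $w$ with
$\mathsf f(s,0)=\mathsf g(s,0)=E(s)$ and
\begin{equation}\label{eq:lax}
 \partial_w\binom{\mathsf f}{\mathsf g}=
 \begin{pmatrix}q^2&-wq-q'\\-wq+q'&w^2-s-q^2\end{pmatrix}
 \binom{\mathsf f}{\mathsf g}.
\end{equation}
Suppressing $s$, put
\[
 \mathsf k(a,b)=\frac{\mathsf f(a)\mathsf f(b)-\mathsf g(a)\mathsf g(b)}{a+b},
 \qquad
 D(s,x)=\bigl(\mathsf k\,\partial_a\partial_b\mathsf k
 -\partial_a\mathsf k\,\partial_b\mathsf k\bigr)(x,-x).
\]

We use the following results of Baik and Rains \cite{BR00}, in the normalisation
\eqref{eq:lax}. Consider Poissonian LPP in $[0,N]^2$ with sources of intensities
$1-aN^{-1/3}$ and $1-bN^{-1/3}$ on the two axes, where $a+b>0$. Give the corner a
geometric weight whose parameter is the product of these intensities. Then the
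passage time is at most $2N+sN^{1/3}$ with probability tending to
$(a+b)F_2(s)\mathsf k(a,b)$. As $s\to+\infty$, the differences $\mathsf f-1$ and
$\mathsf g-e^{w^3/3-sw}$ decay faster than any exponential. As $s\to-\infty$, the
decay of $F_2$ dominates the growth of $\mathsf f$ and $\mathsf g$.

\begin{proposition}\label{prop:law}
Let $\mathfrak h(x,t)=\max_y\{\cB(y)+\cR(y)+\cL(y,0;x,t)\}$. Define
\[
 \tau(r,x,1)=F_2(r+x^2)D(r+x^2,x),\qquad
 \tau(r,x,t)=t^{4/3}\tau(rt^{-1/3},xt^{-2/3},1).
\]
Then
\[
 \PP(\mathfrak h(x,t)\le r)=
 \bigl(\tfrac1{12}\partial_r^4+\partial_r\partial_t+\tfrac14\partial_x^2\bigr)\tau.
\]
\end{proposition}
\begin{proof}
Take Poissonian LPP in $[0,t_1]\times[0,t_2]$, with two source lines along each
axis, of intensities $a_1,a_2$ and $b_1,b_2$. The four lines cross in a
$2\times2$ corner, which carries weights $\xi_{ij}\in\ZZ_{\ge0}$. Let $L^\xi$ be
the passage time. By the RSK correspondence,
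\begin{equation}\label{eq:rsk}
 \tau_m:=\sum_\xi\prod_{i,j}(a_ib_j)^{\xi_{ij}}\,\PP(L^\xi\le m)
 =Z^{-1}\sum_{\lambda_1\le m}s_\lambda(\rho_1)s_\lambda(\rho_2).
\end{equation}
Here $\rho_1$ is the Plancherel specialisation $\mathrm{Pl}_{t_1}$ together with
the variables $a_1,a_2$, and $\rho_2$ is $\mathrm{Pl}_{t_2}$ together with
$b_1,b_2$. Also $\log Z=t_1t_2+t_2(a_1+a_2)+t_1(b_1+b_2)$.

\emph{An exact identity.} Let all four intensities equal one, and set the corner
to zero. Rotate the picture by a half turn. Then $L^0=\max(\lambda_1,\nu_1)$ in
the Schur process \cite{OR03} with weights
\[
 Z^{-1}s_\lambda(\mathrm{Pl}_{t_2})\,s_{\lambda/\kappa}(1,1)\,
 s_{\nu/\kappa}(1,1)\,s_\nu(\mathrm{Pl}_{t_1}).
\]
A partition $\lambda$ with $\lambda_1\le m$ interlaces above $\kappa$ exactly when
it interlaces below $(m,\kappa)$. Using the branching rule twice on each side, we
obtain
\[
 \PP(L^0\le m)=Z^{-1}\sum_{\lambda_1=\lambda_2=m}s_\lambda(\rho_1)s_\lambda(\rho_2).
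\]
By Pieri's rule, $\partial_{t_i}$ removes a box from $s_\lambda(\rho_i)$, and
multiplication by $t_i+2$ adds one. All terms but those at the boundary cancel,
so
\[
 \partial_{t_2}\tau_m=-Z^{-1}\sum_{\kappa_1\le m}
 s_{(m+1,\kappa)}(\rho_1)\,s_{(m,\kappa)}(\rho_2).
\]
Now differentiate in $t_1$. The terms that alter $\kappa$ cancel. What remains is
the mass of $\{\lambda_1=m+1>\lambda_2\}$ minus the mass of $\{\lambda_1=m\}$.
Hence
\begin{equation}\label{eq:toda}
 \PP(L^0\le m+1)=\tau_{m+1}-2\tau_m+\tau_{m-1}-\partial_{t_1}\partial_{t_2}\tau_m.
\end{equation}

\emph{The limit of $\tau_m$.} Put $t_{1,2}=Nt\pm N^{2/3}x$ and $m=2Nt+N^{1/3}r$.
Take $a_i=1-\hat a_iN^{-1/3}$ and $b_j=1-\hat b_jN^{-1/3}$. For corner weights of
order $N^{1/3}$, the rescaled $L^\xi$ converges in law, by \ref{I4} and Donsker's
theorem. Curvature localises the exit point from the sources. The lower tail of
the bulk passage time \cite{BDJ99} dominates the first sum in \eqref{eq:rsk}.
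Hence $N^{-4/3}\tau_m$ converges locally boundedly, and its limit is continuous
in $(\hat a,\hat b)$.

By Gessel's identity, $Z\tau_m$ is a Toeplitz determinant. Let $\tau^{(0)}$ and
$\tau^{(1)}(a,b)$ be the analogues of $\tau_m$ with no source and with one source
on each axis. Sylvester's identity for bordered determinants gives
\[
 (a_1-a_2)(b_1-b_2)\,\tau_m\,\tau^{(0)}_{m+2}
 =\det\bigl[\tau^{(1)}_{m+1}(a_i,b_j)\bigr]_{i,j\le2}.
\]
Take $t=1$ and distinct positive $\hat a_i$, $\hat b_j$, and rescale the rectangle
to a square. By the theorem of Baik and Rains, with $s=r+x^2$, the limit of
$N^{-4/3}\tau_m$ is
\[
 F_2(s)\,\frac{\det[\mathsf k(\hat a_i+x,\hat b_j-x)]}
 {(\hat a_1-\hat a_2)(\hat b_1-\hat b_2)}.
\]
By continuity, the limit for unit intensities is $\tau(r,x,1)$. General $t$
follows by scaling.

\emph{Conclusion.} On smooth test functions, $N^{4/3}$ times the operator in
\eqref{eq:toda} converges to
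$\frac1{12}\partial_r^4+\partial_r\partial_t+\frac14\partial_x^2$. With the corner
set to zero, the sources on each axis converge to
\[
 \max_{0\le y'\le y}\{B_1(y')+B_2(y)-B_2(y')\},
\]
for independent Brownian motions $B_1,B_2$ of variance two. By Pitman's theorem
this is $\cB+\cR$. So the left side of \eqref{eq:toda} converges to
$\PP(\mathfrak h(x,t)\le r)$. The identity therefore holds as distributions. It
holds pointwise because $\tau$ is smooth and $\mathfrak h$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:painleve} and of the smoothness of $M$]
As $r\to-\infty$, the function $\tau$ decays rapidly with all its derivatives. As
$r\to+\infty$, the same is true of $\tau-(r^4/12+rt/3+x^2)$. Since
$M(x)=\EE\mathfrak h(x,1)$, Proposition~\ref{prop:law} shows that $M$ is smooth
and that
\begin{equation}\label{eq:fourth}
 M''(0)=-\frac14\int_\RR\partial_x^4\tau(r,0,1)\,dr.
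\end{equation}

Put $\mathsf e=\frac12e^{-(w^3/3-sw)/2}(\mathsf f+\mathsf g)$ and
$\varrho=(\mathsf f-\mathsf g)/(\mathsf f+\mathsf g)$. Dots denote
$w$-derivatives. From \eqref{eq:lax}, with $\mathsf v=\mathsf p+2q'-w^2/2$,
\[
 \dot\varrho=\mathsf p-\tfrac{w^2}2+2wq\varrho-\mathsf v\varrho^2,\qquad
 \dot{\mathsf e}/\mathsf e=-wq+\mathsf v\varrho,\qquad
 D(s,w)=\mathsf e^4\bigl(\ddot\varrho^{\,2}-\tfrac23\dot\varrho\,\dddot\varrho\bigr).
\]
The initial values are $\varrho=0$ and $\mathsf e=E$. Expanding at $w=0$ gives
$D=E^4(D_0+D_2w^2+D_4w^4+\cdots)$, where
\begin{gather*}
 D_0=-\tfrac43\mathsf{py},\qquad
 D_2=\tfrac83\mathsf y(q\mathsf p-\tfrac12)-4\mathsf p^3,\\
 D_4=\tfrac83\mathsf{zy}(q\mathsf p-\tfrac12)+\tfrac{16}9q\mathsf y^2
 -4\mathsf p^3\mathsf z-\tfrac83\mathsf p^2\mathsf y.
\end{gather*}
With $\Omega=F_2E^4$, the integrand in \eqref{eq:fourth} is
$24[\Omega D_4+(\Omega D_2)'+\frac12(\Omega D_0)'']$. At $+\infty$ we have
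$\Omega D_0=s^4/12+s/3$ and $\Omega D_2=2/3-s^3/3$, up to rapidly decaying errors.
Therefore
\[
 M''(0)=-5+\lim_{R\to\infty}\Bigl(R^3-6\int_{-\infty}^R\Omega D_4\,ds\Bigr),
\]
which is the stated formula.
\end{proof}

\end{document}
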